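\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem*{define}{Definition}

\newcommand{\N}{\mathbf{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\be}{\mathbf{e}}

\title{A nearly optimal constant in the multidimensional F\"uredi--Hajnal bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Klazar and Marcus proved that a $d$-dimensional 0-1 matrix of side $n$ which avoids a $d$-dimensional permutation of $[k]$ has $O(n^{d-1})$ entries equal to 1.
We show that, for every fixed $d\ge2$, the implied constant is at most $2^{\sqrt k(\log k)^{O(1)}}$.
By a construction of Fox, this is optimal apart from the logarithmic factor in the exponent.
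For $d\ge3$ the best previous bound was $2^{O(k)}$, and for $d=2$ our logarithmic factor replaces a factor $\exp(O(\sqrt{\log k}))$.
Bounds of the same form follow for Stanley--Wilf limits and for ordered uniform hypergraphs.
\end{abstract}

\section{Introduction}\label{intro}

An $n\times n$ 0-1 matrix that avoids a fixed $k\times k$ permutation matrix has only $O(n)$ entries equal to 1.
This was conjectured by F\"uredi and Hajnal \cite{FH} and proved by Marcus and Tardos \cite{MT}.
Klazar and Marcus \cite{KM} extended it to the bound $O(n^{d-1})$ for $d$-dimensional matrices.
The power of $n$ cannot be lowered, so the remaining question is the dependence on $k$.
Let $c_d(k)$ be the least constant that works for all $n$ and all $d$-dimensional permutations of $[k]=\{1,\dots,k\}$.
We prove that, for every fixed $d\ge2$,
$$
\log c_d(k)\le\sqrt k\,(\log k)^{O(1)}.
$$

The proofs in \cite{MT} and \cite{KM} give $\log c_d(k)=O(k\log k)$.
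This was lowered to $O(k)$ by Fox \cite{Fox} for $d=2$ and by Geneson and Tian \cite{GT} for all $d$.
Fox also showed that $\log c_2(k)=\Omega(\sqrt k)$; for this form of his result see \cite[Section~1]{CK}.
For \emph{almost all} two-dimensional permutations, the logarithm of the constant was bounded by $k^{2/3+o(1)}$ by Cibulka and Kyn\v cl \cite{CK}, and then by $O(\sqrt k(\log k)^{5/2})$ by Geneson \cite{Gen}.
The closest work to ours is the very recent preprint \cite{Max}, which proves $\log c_2(k)=k^{1/2+o(1)}$ with an error factor of the form $\exp(O(\sqrt{\log k}))$.
For $d\ge3$ we know of no bound better than $O(k)$, even for almost all permutations; Zhang \cite{Zh} suggested $k^{2/3+o(1)}$ as a target in that case.

In Section~\ref{main} we state the theorem and its consequences.
In Section~\ref{reduce} we reduce it to a statement about matrices of density $1/2$.
In Section~\ref{obst} we cover the zeros of a suitable piece of such a matrix by a few small sets.
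Those that involve three or more coordinates turn out to be negligible, which is why the exponent $1/2$ does not depend on $d$.
In Section~\ref{embed} we place the permutation outside these sets, in $O(\log\log k)$ rounds that each lose a constant factor.

Throughout, $\log$ is the binary logarithm, and implied constants may depend on $d$.

\section{The bound and its consequences}\label{main}

We follow the terminology of \cite{KM}, except that we do not record the side lengths as part of a matrix.

\begin{define}
A $d$-\emph{dimensional matrix} is a finite set $M\subset\N^d$, where $\N=\{1,2,\dots\}$, and its elements are its \emph{edges}.
If $M\subset[n]^d$, we say that $M$ has \emph{side} $n$ and \emph{density} $|M|/n^d$.
A $d$-\emph{dimensional permutation of} $[k]$ is a matrix $P\subset[k]^d$ in which every coordinate takes every value exactly once.
The matrix $M$ \emph{contains} $P$ if some increasing injections $[k]\to\N$, one for each coordinate, map $P$ into $M$.
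Otherwise $M$ \emph{avoids} $P$.
\end{define}

Let $f(n,P,d)$ be the largest size of a matrix of side $n$ avoiding $P$, and let $f(n,k,d)$ be its maximum over the $d$-dimensional permutations $P$ of $[k]$.

\begin{thm}\label{thm:main}
For every $d\ge2$ there is a constant $C$ such that, for all $k\ge3$ and $n\ge1$,
$$
f(n,k,d)\le 2^{\sqrt k(\log k)^C}\,n^{d-1}.
$$
\end{thm}

The factor $\sqrt k$ is needed in every dimension.
Indeed, let $P'$ be the projection of $P$ to the first two coordinates.
If $M'$ avoids $P'$ then $M'\times[n]^{d-2}$ avoids $P$, so $f(n,P,d)\ge n^{d-2}f(n,P',2)$.
Fox found permutations $P'$ with $\lim_n f(n,P',2)/n\ge2^{\Omega(\sqrt k)}$, and by \cite{Max} all but a fraction $2^{-k}$ of the permutations of $[k]$ have this property when $k$ is large.
Thus Theorem~\ref{thm:main} determines the logarithm of the constant up to a power of $\log k$, both for the worst $P$ and for almost every $P$.

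To a permutation $P$ of $[k]$ we associate the ordered hypergraph $G(P)$ on $[dk]$ with the edges $\{p_1,k+p_2,\dots,(d-1)k+p_d\}$, $p\in P$.

\begin{cor}\label{cor}
Let $k\ge3$.
\begin{enumerate}
\item For every permutation $\pi$ of $[k]$, at most $2^{\sqrt k(\log k)^{O(1)}n}$ permutations of $[n]$ avoid $\pi$.
\item For every $d$-dimensional permutation $P$ of $[k]$, a simple $d$-uniform hypergraph on $[n]$ with no ordered copy of $G(P)$ has at most $2^{\sqrt k(\log k)^{O(1)}}n^{d-1}$ edges.
\end{enumerate}
\end{cor}
\begin{proof}
The number in the first part is at most $s^n$, where $s$ is the Stanley--Wilf limit of $\pi$ \cite{Ar}, and Cibulka \cite{Ci} proved that $s\le2.88\,c_2(k)^2$.

For the second part we use a reduction from \cite{Zh}.
Extend $P$ to a permutation $P^+$ of $[k+d-1]$ by adding, for each $i<d$, an edge that follows all of $P$ in coordinate $i$ and precedes all of $P$ in coordinate $i+1$.
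Write the edges of the hypergraph as increasing $d$-tuples.
If the resulting matrix contains $P^+$, then in the copy of $P$ all $i$-th coordinates are smaller than all $(i+1)$-st coordinates, so it is a copy of $G(P)$.
Hence there are at most $f(n,k+d-1,d)$ edges.
\end{proof}

Uniformity is essential here.
Split $[n]$ into intervals of length $2k-1$ and take all nonempty subsets of these intervals.
This hypergraph has $2^{\Omega(k)}n$ edges and avoids, in the sense of \cite[Section~2]{KM}, the graph of every permutation of $[k]$.

For the proof we need Fox's interval minors \cite{Fox}.

\begin{define}
A matrix $N$ is a \emph{minor} of $M$ if for each $i\in[d]$ there are intervals $I_{i,1}<I_{i,2}<\cdots$ in $\N$ such that $M$ meets $I_{1,a_1}\times\dots\times I_{d,a_d}$ for every edge $a$ of $N$.
\end{define}

A minor of a minor is a minor, and if a minor of $M$ contains a permutation then so does $M$.
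We split Theorem~\ref{thm:main} into two statements.

\begin{thm}\label{thm:reduce}
For every $d\ge2$ there is an $A$ such that, for all large integers $r$, every matrix of side $n$ with more than $2^{Ar^2}n^{d-1}$ edges has a minor of side $2^r$ and density at least $1/2$.
\end{thm}

\begin{thm}\label{thm:dense}
For every $d\ge2$ there is a $B$ such that, for all large $k$ and all integers $r\ge k^{1/4}(\log k)^B$, every matrix of side $2^{2r}$ and density at least $1/2$ contains every $d$-dimensional permutation of $[k]$.
\end{thm}

Together they give $f(n,k,d)\le2^{4Ar^2}n^{d-1}$ with $r=\lceil k^{1/4}(\log k)^B\rceil$, for large $k$.
As $f(n,k,d)$ is nondecreasing in $k$, the remaining $k\ge3$ are covered by increasing $C$.
This proves Theorem~\ref{thm:main}.

\section{A reduction to dense matrices}\label{reduce}

For $d=2$, a reduction of this kind is due to Cibulka and Kyn\v cl \cite[Theorem~1.5]{CK}.
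Our first lemma combines their contraction argument with the block recursion of \cite{MT,KM}.
Call a matrix $(u,a)$-\emph{sparse} if all its minors of side $u$ have density at most $u^{-1/a}$.

\begin{lemma}\label{lem:poly}
For all $d,a\in\N$ there is a $C$ such that, for every integer $u\ge2^a$, a $(u,a)$-sparse $d$-dimensional matrix of side $n$ has at most $u^Cn^{d-1}$ edges.
\end{lemma}
\begin{proof}
We use induction on $d$, for all $a$ at once.
For $d=1$ a sparse matrix has fewer than $u$ edges.
Let $d\ge2$, let $M$ be $(u,a)$-sparse, and put $\delta=u^{-1/a}\le1/2$.

We first show, by induction on $j$, that every minor $N\subset[u^j]^{d-1}\times[m]$ of $M$ satisfies
\begin{equation}\label{eq:tall}
|N|\le(\delta^jm+u)\,u^{j(d-1)}.
\end{equation}
This is clear for $j=0$.
For $j\ge1$, divide $[u^j]^{d-1}$ into cubes of side $u$ and contract them to get a minor $N'\subset[u^{j-1}]^{d-1}\times[m]$.
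If $y$ edges of $N'$ lie over a given cube, then the edges of $N$ over that cube use $y$ values of the last coordinate.
These values form at most $y/u+1$ groups of size at most $u$, and each group carries at most $\delta u^d$ edges.
Hence
$$
|N|\le\delta u^d\bigl(|N'|/u+u^{(j-1)(d-1)}\bigr)\le(\delta^jm+2\delta u)\,u^{j(d-1)},
$$
which gives (\ref{eq:tall}).
Now set $m=u^{4d}$, $U=u^{4da}$ and $s=u^{4d-5}$.
By (\ref{eq:tall}), a minor of $M$ in $[U]^{d-1}\times[m]$ has at most $2uU^{d-1}$ edges.
The same holds with any other coordinate in place of the last.

Let $F(n)$ be the largest size of a $(u,a)$-sparse matrix of side $n$, and suppose that $M$ has side $mn$.
Divide it into blocks of side $m$.
At most $F(n)$ blocks are nonempty.
Call a block $i$-\emph{wide} if its edges use more than $s$ values of coordinate $i$.
A block that is not wide for any $i$ has at most $s^d\le m^{d-1}/2$ edges.

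Fix $i$ and one of the $n$ intervals in coordinate $i$.
Let $W\subset[n]^{d-1}$ be the set of positions of the $i$-wide blocks over this interval.
A minor $W'$ of $W$ of side $U$ yields a minor of $M$ of the shape just considered with at least $s|W'|$ edges.
So $W'$ has density at most $2u/s\le1/u$, which means that $W$ is $(U,4da)$-sparse.
By induction, $|W|\le U^{C'}n^{d-2}$ with $C'=C'(d,a)$.
Therefore
$$
F(mn)\le\tfrac12m^{d-1}F(n)+dm^dU^{C'}n^{d-1}.
$$
It follows that $F(n)\le2dmU^{C'}n^{d-1}$ when $n$ is a power of $m$.
For other $n$ we lose a further factor $m^{d-1}$.
\end{proof}

\begin{lemma}\label{lem:entropy}
Let $a=20d^2$, let $r$ be large, and let $R=16ar^2$.
A matrix $M$ of side $2^R$ and density more than $2^{-R/a}$ has a minor of side $2^r$ and density at least $1/2$.
\end{lemma}
\begin{proof}
Put $q=4r$ and $L=aq$, so that $R=qL$.
Let $X$ be a uniformly random edge of $M$, and write each $X_i-1$ with $L$ digits in base $2^q$.
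For $\bl\in\{0,\dots,L\}^d$, let $X[\bl]$ consist of the $l_i$ leading digits in coordinate $i$, for all $i$.
If $l_i<L$, let $\eta_i(\bl)\in[0,q]$ be the entropy of the next digit in coordinate $i$, given $X[\bl]$.

Choose $\bl$ uniformly from $\{0,\dots,L-1\}^d$.
By the chain rule, the sum of $\eta_i(\bl)$ over $l_i$ is at least $H(X)-(d-1)R\ge R-R/a$.
Thus $\E(1-\eta_i(\bl)/q)\le1/a$.
Let $\be_j$ be the $j$-th unit vector.
Telescoping in each of $l_1,\dots,l_{i-1}$ in turn gives
$$
\E\bigl(\eta_i(\bl)-\eta_i(\bl+\be_1+\dots+\be_{i-1})\bigr)\le(i-1)q/L=(i-1)/a.
$$
Given $\bl$ and the value of $X[\bl]$, let $\mu$ be the joint law of the $d$ next digits, and let $\mu_1,\dots,\mu_d$ be its marginals.
Averaged over $X[\bl]$, the entropy $H(\mu_i)$ equals $\eta_i(\bl)$, and $H(\mu)$ equals $\sum_i\eta_i(\bl+\be_1+\dots+\be_{i-1})$.
So we can fix $\bl$ and $X[\bl]$ such that
$$
\Bigl(\sum_iH(\mu_i)-H(\mu)\Bigr)+\sum_i\Bigl(1-\frac{H(\mu_i)}q\Bigr)\le\frac{d^2}a=\frac1{20}.
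$$
All the bracketed terms are nonnegative.

The support $N$ of $\mu$, with the digits numbered from 1, is a minor of $M$.
The first bracket is the relative entropy of $\mu$ with respect to $\nu=\mu_1\times\dots\times\mu_d$.
By Jensen's inequality it is at least $-\log\nu(N)$, so $\nu(N)\ge0.95$.
Let $\theta_i$ be the total mass of the atoms of $\mu_i$ that exceed $2^{-q/2}$.
Then $H(\mu_i)\le1+\theta_iq/2+(1-\theta_i)q$, whence $\sum_i\theta_i\le0.1+2d/q$.

Take $2^r$ independent samples from each $\mu_i$.
A given sample coincides with another sample from the same $\mu_i$ with probability at most $\theta_i+2^{-r}$.
Among the $2^{rd}$ tuples of samples, the expected proportion that lie in $N$ and involve no repeated sample is therefore at least $0.85-2d/q-d2^{-r}\ge1/2$.
For a suitable outcome, these tuples form the required minor.
\end{proof}

Theorem~\ref{thm:reduce} follows.
By Lemma~\ref{lem:entropy}, a matrix with no minor of side $2^r$ and density at least $1/2$ is $(2^R,a)$-sparse.
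By Lemma~\ref{lem:poly}, it has at most $2^{O(r^2)}n^{d-1}$ edges.

\section{Obstacles in a dense matrix}\label{obst}

From now on $k$ is large in terms of $d$.
We begin by fixing the parameters of the rounds.
Put
$$
h_0=\Bigl\lceil\frac{\log k}2\Bigr\rceil,\qquad h_t=h_{t-1}-\Bigl\lceil\frac{h_{t-1}}{50(d+1)}\Bigr\rceil,
$$
and stop at the first $T$ with $h_T=0$.
Then $T=O(\log\log k)$.
Put $n_0=1$, $z_0=0$ and, for $t\in[T]$,
\begin{gather*}
b_t=2^{h_{t-1}-h_t},\qquad n_t=b_1\cdots b_t=2^{h_0-h_t},\\
L_t=\lceil3d\,b_t^d\ln k\rceil,\qquad z_t=z_{t-1}+L_t\log b_t.
\end{gather*}
Finally, let $z=z_{T+1}=z_T+\lceil\log k\rceil+2$.
Note that $\sqrt k\le n_T<2\sqrt k$.

Since $b_t^{d+1}=O(2^{h_{t-1}/50})$, we have $z_t-z_{t-1}=O(2^{h_{t-1}/50}\log k)$ for $t\in[T+1]$.
The $h_t$ are distinct integers, so the same estimate holds for $z-z_{t-1}$.
Using also $h_t\ge h_{t-1}/25-1$, we get
\begin{equation}\label{eq:sched}
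z=O(k^{1/100}\log k),\qquad n_t(z-z_{t-1})^2=O(\sqrt k\log^2k)\quad(t\in[T]).
\end{equation}

An \emph{interval of depth} $l$ is a dyadic subinterval of $[0,1)$ of length $2^{-l}$.
A \emph{pixel} is a product of intervals of depth $z$.
We identify $[2^z]^d$ with the set of pixels in $[0,1)^d$.

\begin{define}
An \emph{obstacle} is a union $Z$ of pixels in $[0,1)^S$, where $S=S(Z)$ is a nonempty subset of $[d]$.
A point or pixel of $[0,1)^d$ \emph{hits} $Z$ if its projection to the coordinates in $S$ lies in $Z$.
An $\varepsilon$-\emph{family} is a list of obstacles, each assigned to one of the following kinds.
\begin{itemize}
\item \emph{Simple:} $|S|=1$ and $Z$ has measure at most $\varepsilon$.
\item \emph{Temporary:} $|S|=2$, and $Z$ comes with a \emph{deadline} $t(Z)\in[T]$ and a \emph{coarse} coordinate in $S$. Membership in $Z$ depends on the coarse coordinate only through the interval of depth $z_{t(Z)}$ containing it. The measure of $Z$ is at most $\varepsilon/n_{t(Z)}$.
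\item \emph{Permanent:} $|S|=j\ge2$ and $Z$ has measure at most $\varepsilon k^{1/j-1}$.
\end{itemize}
\end{define}

\begin{lemma}\label{lem:obst}
Let $r\ge k^{1/4}$, and let $M$ have side $2^{2r}$ and density at least $1/2$.
There are a minor $N$ of $M$ of side $2^z$ and an $\varepsilon$-family of $K=O(\log\log k)$ obstacles, with
$$
\varepsilon=O\bigl(k^{-1/20}+r^{-2}\sqrt k\log^3k\bigr),
$$
such that every pixel which hits no obstacle is an edge of $N$.
\end{lemma}
\begin{proof}
View the indicator of $M$ as a function $\phi$ on $[0,1)^d$ that is constant on products of intervals of depth $2r$.
Let $E_{i,l}$ be the operator that averages coordinate $i$ over the intervals of depth $l$.
These operators are commuting orthogonal projections in $L^2$.
Choose $o_1,\dots,o_d$ independently and uniformly from $\{0,\dots,r-1\}$.
By (\ref{eq:sched}), $o_i+z\le2r$.
Write
$$
E_i=E_{i,o_i},\qquad D_i(s,t)=E_{i,o_i+z_t}-E_{i,o_i+z_s}.
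$$
The function
$$
\bar\phi=\prod_{i=1}^d\bigl(E_i+D_i(0,T+1)\bigr)\phi
$$
gives the density of $M$ in the boxes whose sides have depths $o_i+z$.
Expand the product.
In each term with exactly two factors $D$, say in coordinates $i<i'$, substitute
\begin{multline}\label{eq:pair}
D_i(0,T+1)D_{i'}(0,T+1)=D_i(T,T+1)D_{i'}(T,T+1)\\
+\sum_{t=1}^T\bigl(D_i(t-1,t)D_{i'}(t-1,T+1)+D_{i'}(t-1,t)D_i(t,T+1)\bigr).
\end{multline}
This writes $\bar\phi$ as the sum of $\phi_0=E_1\cdots E_d\phi$ and $K\le2^d+d^2T$ functions of the form
$$
\psi=\prod_{i\in S}D_i(s_i,t_i)\prod_{i\notin S}E_i\,\phi,\qquad S\ne\emptyset.
$$

For such a $\psi$ put $\tau(\psi)=\prod_{i\in S}\bigl((z_{t_i}-z_{s_i})/r\bigr)$.
The functions $\Delta_{\bl}=\prod_{i\in S}(E_{i,l_i}-E_{i,l_i-1})\phi$, $\bl\in\N^S$, are pairwise orthogonal, and $\sum_{\bl}\|\Delta_{\bl}\|_2^2\le1$.
Moreover, $\|\psi\|_2^2$ is at most the sum of $\|\Delta_{\bl}\|_2^2$ over the $\bl$ with $o_i+z_{s_i}<l_i\le o_i+z_{t_i}$ for all $i\in S$.
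A given $\bl$ satisfies these inequalities with probability at most $\tau(\psi)$.
Hence $\E\|\psi\|_2^2\le\tau(\psi)$.

Now let $Q$ be a uniformly random box whose sides have depths $o_1,\dots,o_d$.
On $Q$ the function $\phi_0$ is constant.
This constant is at most 1 and has mean at least $1/2$, so it is at least $1/4$ with probability at least $1/3$.
Let $Z_\psi$ be the subset of $Q$ on which $|\psi|\ge1/(4K)$.
Its relative measure in $Q$ has mean at most $16K^2\tau(\psi)$.
So, with probability at least $3/4$, every $Z_\psi$ has relative measure at most $64K^3\tau(\psi)$.

Fix an outcome for which both events hold, and rescale $Q$ to $[0,1)^d$.
Let $N$ consist of the pixels on which $\bar\phi>0$; this is a minor of $M$.
On $Q$, the function $\psi$ depends only on the coordinates in $S$, so $Z_\psi$ defines an obstacle.
A pixel that hits no obstacle has $\bar\phi>1/4-K/(4K)=0$.

It remains to check the kinds, using (\ref{eq:sched}) and $K^3=O(\log k)$.
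If $|S|=1$, then $\tau=z/r=O(k^{-0.24}\log k)$, and the obstacle is simple.
The first term in (\ref{eq:pair}) has $\tau=O(r^{-2}\log^2k)$ and gives a permanent obstacle.
The two terms with index $t$ have $n_t\tau=O(r^{-2}\sqrt k\log^2k)$.
They give temporary obstacles with deadline $t$ and with coarse coordinates $i$ and $i'$, respectively.
Finally, if $|S|=j\ge3$, then
$$
k^{1-1/j}\tau=O\bigl(k^{1-1/j-0.24j}\log^jk\bigr).
$$
The exponent of $k$ is less than $-0.053$ for every $j\ge3$, so these obstacles are permanent.
\end{proof}

\section{The embedding}\label{embed}

We need two general lemmas.
The first turns bounds on expectations into simultaneous bounds, at the cost of the constant factor $\kappa=(4d)^d$.
Its proof uses the rounding method of Beck and Fiala \cite{BF} and of Karp et al.\ \cite{Karp}.

\begin{lemma}\label{lem:select}
Let $V_1,\dots,V_d$ be disjoint finite sets, and let $\xi_v$, $v\in\bigcup V_i$, be independent random variables with finitely many values.
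Let $(F_e)$ be a finite family of nonnegative random variables.
Each index $e$ has a support with at most one element from each $V_i$, and $F_e$ is a function of the $\xi_v$ with $v$ in this support; we write $v\in e$ for these $v$.
If $\lambda>0$ and $\sum_{e\ni v}\E F_e\le\lambda$ for every $v$, then for some outcome $\sum_{e\ni v}F_e\le\kappa\lambda$ for every $v$.
\end{lemma}
\begin{proof}
We fix the variables of one class $V_i$ so that the hypothesis holds conditionally with $4d\lambda$ in place of $\lambda$.
Doing this for $i=1,\dots,d$ proves the lemma.

Call a value $x$ of $\xi_v$, $v\in V_i$, \emph{admissible} if $\sum_{e\ni v}\E(F_e\mid\xi_v=x)\le2\lambda$.
The admissible values have total probability at least $1/2$.
Let $y_{v,x}$ be the probability of $x$ conditioned on admissibility.
For admissible $x$ and $u\notin V_i$ put
$$
a_{v,x}(u)=\sum_{e\ni u,v}\E(F_e\mid\xi_v=x).
$$
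Then $\sum_ua_{v,x}(u)\le\theta$, where $\theta=2(d-1)\lambda$.
Let $c(u)$ be the sum of $\E F_e$ over the $e\ni u$ whose support misses $V_i$.
Since $y_{v,x}$ is at most twice the probability of $x$,
$$
\Lambda(u):=c(u)+\sum_{v,x}y_{v,x}a_{v,x}(u)\le2\lambda.
$$

We now change the $y_{v,x}$ to zeros and ones, keeping $\sum_xy_{v,x}=1$ for all $v$.
Call $(v,x)$ \emph{floating} if $0<y_{v,x}<1$.
Call $u$ \emph{active} if the sum of $a_{v,x}(u)$ over the floating pairs exceeds $2\theta$.
Suppose that there are $m>0$ floating pairs.
Then fewer than $m/2$ elements $u$ are active, and at most $m/2$ elements $v$ occur in floating pairs.
So we can move the floating entries along a line that preserves every $\sum_xy_{v,x}$ and every active $\Lambda(u)$, until one of them reaches 0 or 1.
Repeat this until nothing floats.

Once $u$ is inactive it stays inactive, and $\Lambda(u)$ subsequently changes by at most $2\theta$ in total.
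At the end each $v\in V_i$ has selected an admissible value, and $\Lambda(u)\le2\lambda+2\theta\le4d\lambda$ for all $u\notin V_i$.
\end{proof}

The second lemma is a standard entropy increment argument.
It says that a function looks almost flat at a random scale.

\begin{lemma}\label{lem:flat}
Let $b\ge2$, $j\le d$ and $L\ge3d\,b^d\ln k$ be integers, and let $g:[0,1)^j\to[k^{-2},2]$ have mean $\bar g$.
Independently for each $i\in[j]$, choose $l_i$ uniformly from $\{0,\dots,L-1\}$, and then choose a uniformly random $b$-adic interval $Y_i$ of length $b^{-l_i}$.
Cut each $Y_i$ into $b$ equal intervals, and let $\hat g$ be the largest mean of $g$ on the $b^j$ resulting boxes.
Then $\E\hat g\le9\bar g$.
\end{lemma}
\begin{proof}
Let $g_{\bl}$ be obtained by averaging $g$ over the $b$-adic boxes with sides $b^{-l_i}$, and put $\Psi(\bl)=\int g_{\bl}\ln g_{\bl}$.
All values of $\Psi$ lie between $\bar g\ln k^{-2}$ and $\bar g\ln2$.
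Let $\bl'=\bl+(1,\dots,1)$.
Telescoping in one coordinate at a time gives
$$
\E\bigl(\Psi(\bl')-\Psi(\bl)\bigr)\le\frac{3j\bar g\ln k}L\le\frac{\bar g}{b^d}.
$$
The difference $\Psi(\bl')-\Psi(\bl)$ is the integral of
$$
\chi=g_{\bl'}\ln(g_{\bl'}/g_{\bl})-g_{\bl'}+g_{\bl}.
$$
We have $\chi\ge0$ everywhere, and $\chi\ge g_{\bl'}$ wherever $g_{\bl'}\ge8g_{\bl}$.
Thus $g_{\bl'}\le8g_{\bl}+\chi$.
So $\hat g$ is at most the mean of $8g_{\bl}+b^j\chi$ on $Y_1\times\dots\times Y_j$, and $\E\hat g\le8\bar g+\bar g$.
\end{proof}

Fix a permutation $P$ of $[k]$ and the obstacles given by Lemma~\ref{lem:obst}.
We locate the edges of $P$ with increasing precision at times $t=0,1,\dots,T$.

\begin{define}
A \emph{layout at time} $t$ consists of a partition $V_i$ of $[k]$ into intervals, called \emph{parts}, for each coordinate $i$, together with two sets for each part $v$.
The first is an interval $X_v$ of depth $z_t$, such that $X_v<X_{v'}$ whenever $v<v'$ in the same $V_i$.
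The second is a \emph{forbidden set} $U_v$, which is a union of intervals of depth $z$.
\end{define}

Parts in different coordinates are regarded as distinct.
For $p\in P$ let $v_i(p)\in V_i$ be the part containing $p_i$.
An obstacle is \emph{live} at time $t$ if it is permanent, or temporary with $t(Z)>t$.
We require of every layout that, for each $p\in P$, the set
$$
\prod_{i=1}^d\bigl(X_{v_i(p)}\setminus U_{v_i(p)}\bigr)
$$
has no point that hits an obstacle which is not live.

The $Z$-\emph{cell} of an edge $p$ is the tuple $e=(v_i(p))_{i\in S(Z)}$.
Let $w(e)\ge1$ be the number of edges of $P$ with this cell.
Let $\rho(Z,e)$ be $k^{-2}$ plus the density of $Z$ in $\prod_{v\in e}X_v$, and let $\rho(v)$ be $k^{-2}$ plus the density of $U_v$ in $X_v$.
For a permanent obstacle with $|S(Z)|=j$, put $\sigma_t=\sigma_t(Z)=\max(1,k^{1/j}/n_t)$.
Define the weights
$$
\omega_t(Z,e)=
\begin{cases}
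n_{t(Z)}/n_t&\text{if $Z$ is temporary,}\\
\sigma_t^{j-1}+w(e)/\sigma_t&\text{if $Z$ is permanent.}
\end{cases}
$$
The \emph{load} of a part $v$ at time $t$ is
\begin{equation}\label{eq:load}
\rho(v)+\sum_{Z\text{ live}}\ \sum_{e\ni v}\omega_t(Z,e)\,\rho(Z,e),
\end{equation}
where $e$ runs over the $Z$-cells.
The term $w(e)/\sigma_t$ measures how many edges are likely to hit $Z$, and it is reduced by cutting the parts.
The term $\sigma_t^{j-1}$ keeps the contribution of any single edge small enough for the cuts to be balanced.

At time 0 we take a single part $v=[k]$ in each coordinate, with $X_v=[0,1)$.
Its forbidden set is the union of the simple obstacles in that coordinate.
A temporary obstacle has weight $n_{t(Z)}$ and a permanent one has weight $2k^{1-1/j}$.
So all loads are at most
\begin{equation}\label{eq:start}
\lambda_0=O\bigl(K(\varepsilon+1/k)\bigr).
\end{equation}

\begin{lemma}\label{lem:round}
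Let $t\in[T]$.
If there is a layout at time $t-1$ with all loads at most $\lambda$, then there is a layout at time $t$ with all loads at most $45\kappa^2\lambda$.
\end{lemma}
\begin{proof}
Write $b=b_t$.
Until the last step, sums over $Z$ run over the obstacles that are live at time $t-1$.

\emph{Step 1: choosing scales.}
Each part $v$ independently chooses an interval $Y_v\subset X_v$ as in Lemma~\ref{lem:flat}, with $L=L_t$ and with $X_v$ in place of $[0,1)$.
Cut $Y_v$ into $b$ equal intervals.
Let $\hat\rho(v)$ and $\hat\rho(Z,e)$ be the largest values that $\rho(v)$ and $\rho(Z,e)$ can take when each $X_u$ is replaced by one of the $b$ pieces of $Y_u$.
By Lemma~\ref{lem:flat}, their expectations are at most $9\rho(v)$ and $9\rho(Z,e)$.
By Lemma~\ref{lem:select}, we can fix the $Y_v$ so that, for every $v$,
\begin{equation}\label{eq:hat}
\hat\rho(v)+\sum_Z\sum_{e\ni v}\omega_{t-1}(Z,e)\,\hat\rho(Z,e)\le\mu:=9\kappa\lambda.
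\end{equation}

\emph{Step 2: cutting the parts.}
Let $v\in V_i$ and $x\in v$, and let $p$ be the edge of $P$ with $p_i=x$.
Put
$$
m(x)=\sum_Z\frac{\hat\rho(Z,e_Z)}{\sigma_t(Z)},
$$
where the sum is over the permanent $Z$ with $i\in S(Z)$, and $e_Z$ is the $Z$-cell of $p$.
We have $\omega_{t-1}\ge1$, $\sigma_t\ge1$ and $\sigma_t\ge\sigma_{t-1}/b$.
So (\ref{eq:hat}) gives
$$
m(x)\le\mu\qquad\text{and}\qquad\sum_{x\in v}m(x)\le b\mu.
$$
Assign $x$ to the least $a\in[b]$ for which $\sum_{y\in v,\,y\le x}m(y)\le a\mu$.
This cuts $v$ into at most $b$ intervals $v'$, each with $\sum_{x\in v'}m(x)\le2\mu$.
These are the new parts.
The part with index $a$ receives the $a$-th piece of $Y_v$ and inherits the forbidden set $U_v$.

We estimate the sum (\ref{eq:load}) for a new part $v'\subset v$, with the weights $\omega_t$.
Clearly $\rho(v')\le\hat\rho(v)$.
Each new $Z$-cell $e'\ni v'$ refines an old one $e\ni v$, and $\rho(Z,e')\le\hat\rho(Z,e)$.
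If $|S(Z)|=j$, at most $b^{j-1}$ new cells containing $v'$ refine the same $e$.
For temporary $Z$ we have $j=2$ and $b\,\omega_t=\omega_{t-1}$.
For permanent $Z$ with $\sigma_t>1$ we have $b^{j-1}\sigma_t^{j-1}=\sigma_{t-1}^{j-1}$.
Hence, by (\ref{eq:hat}), the term $\rho(v')$, the temporary obstacles, and the terms $\sigma_t^{j-1}$ with $\sigma_t>1$ together contribute at most $\mu$.

The terms $w(e')/\sigma_t$ contribute at most $\sum_{x\in v'}m(x)\le2\mu$.
The terms $\sigma_t^{j-1}$ with $\sigma_t=1$ are at most $w(e')/\sigma_t$, so they contribute at most $2\mu$ as well.
The total is at most $5\mu$.

\emph{Step 3: passing to depth $z_t$.}
The new intervals have depth at most $z_{t-1}+L_t\log b=z_t$.
Replace each of them, independently, by a uniformly random subinterval of depth $z_t$.
This preserves every $\rho$ in expectation.
By Lemma~\ref{lem:select}, for some outcome all the sums are at most $5\kappa\mu=45\kappa^2\lambda$.

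\emph{Step 4: meeting the deadlines.}
Let $Z$ be temporary with $t(Z)=t$, so that $\omega_t=1$.
Let $e=(u,v)$ be a $Z$-cell, with $u$ in the coarse coordinate.
As $X_u$ has depth $z_t$, we have $Z\cap(X_u\times X_v)=X_u\times W$ for some union $W$ of intervals of depth $z$.
Add $W$ to $U_v$.
This increases $\rho(v)$ by at most $\rho(Z,e)$, which is a term that now leaves the sum for $v$.
Do this for all such $Z$ and $e$.
No sum increases, and the requirement on a layout now holds for these obstacles.
It still holds for the other obstacles that are not live, because intervals have only shrunk and forbidden sets have only grown.
\end{proof}

We finish by shifting each part as a rigid block, as Geneson \cite{Gen} does for random permutations.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
By (\ref{eq:start}), Lemmas~\ref{lem:obst} and \ref{lem:round}, and $T=O(\log\log k)$, there is a layout at time $T$ with all loads at most
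$$
\lambda=(45\kappa^2)^T\lambda_0\le(\log k)^{O(1)}\bigl(k^{-1/20}+r^{-2}\sqrt k\bigr).
$$
If $B$ and $k$ are large enough, then $\lambda<4^{-d}/\kappa$.
At time $T$ only the permanent obstacles are live.
Since $n_T\ge\sqrt k$, they all have $\sigma_T=1$, so $\omega_T(Z,e)\ge w(e)$.

Each $X_v$ consists of $J=2^{z-z_T}\ge4k$ intervals of depth $z$.
As $\rho(v)<1/2$, at least $J/2$ of them are not forbidden.
List these in order, and map the elements of $v$ increasingly to $|v|$ consecutive members of the list.
Choose the starting position uniformly at random, independently for different parts.
There are at least $J/2-k\ge J/4$ starting positions, so each element of $v$ goes to any given interval with probability at most $4/J$.

This defines an increasing injection in each coordinate and sends each $p\in P$ to a pixel.
That pixel hits no simple or temporary obstacle.
For permanent $Z$, let $F_{Z,p}$ be the indicator of the event that it hits $Z$.
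This variable depends only on the parts in the $Z$-cell $e$ of $p$, and $\E F_{Z,p}\le4^d\rho(Z,e)$.
So for each part $v$, the expectations of the variables supported on cells containing $v$ add up to at most $4^d\lambda$.
By Lemma~\ref{lem:select}, for some outcome the corresponding sums are all at most $4^d\kappa\lambda<1$, and so every $F_{Z,p}$ is zero.
Then $N$ contains $P$, and therefore so does $M$.
\end{proof}

\section{Concluding remarks}

The natural goal is $\log c_d(k)=\Theta(\sqrt k)$, and we have not reached it.
Logarithms are lost in Lemma~\ref{lem:flat}, in the last $\log k$ levels of the embedding, and in the constant factor paid in each round.
The last of these losses is the largest, and it makes our exponent $C$ of order $d^2\log d$ for large $k$.
We conjecture that $\log c_d(k)=\Theta(\sqrt k)$ for every fixed $d\ge2$.
By Theorem~\ref{thm:reduce}, it would be enough to prove Theorem~\ref{thm:dense} for some $r=O(k^{1/4})$.

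Our proof was found independently of \cite{Max}, and we have not compared the two arguments.
Using one branching number $b$ in all rounds leads to an error factor $\exp(O(\sqrt{\log k}))$, as in that paper, so some overlap of ideas for $d=2$ is likely.
The polylogarithmic factor comes from letting $b_t$ decrease with $t$, and the temporary obstacles are what allow the early rounds to use many levels.

\end{document}
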